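\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\bb}{\mathbf b}
\newcommand{\ee}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Asymptotics for rough integers with a divisor in an interval]
{Asymptotic formulas for rough integers with a divisor in a given interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

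\begin{abstract}
Ford found the order of magnitude of the number of $n\le x$ with a divisor in
$(y,2y]$ and with all prime factors exceeding $w$. We prove an asymptotic
formula for this number throughout his range of $x,y,w$, and extend it to
intervals $(y,z]$ of any length. As an application we count asymptotically the
$w$-rough entries of the $N\times N$ multiplication table for all $w\le N/2$,
and find exactly when almost all products of two rough numbers are distinct.
\end{abstract}
\maketitle

\section{Introduction}

Write $H(x,y,z;\cA)$ for the number of $n\le x$ in $\cA$ having at least one
divisor in $(y,z]$, and $\cR_w$ for the set of $w$-rough integers, those whose
prime factors all exceed $w$. Ford found the order of magnitude of
$H(x,y,z;\mathbb N)$ in \cite{F}, and turned to rough numbers in \cite{FR}. Put
$\log_2=\log\log$ and
\[
\delta=\frac{\log_2w}{\log_2y},\qquad \delta_0=1-\frac1{\log4},\qquad
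\cE=1-\frac{1+\log_22}{\log2}.
\]
The main theorem of \cite{FR} gives, for $4\le w\le y/8$ and $y\le\sqrt x$,
\begin{equation}\label{ford}
H(x,y,2y;\cR_w)\asymp
\begin{cases}
x/\log^2w&(\delta\ge\delta_0),\\[2pt]
\dfrac{x\delta\,(\log y)^{-\cE+\log(1-\delta)/\log2}}
{1+(\delta_0-\delta)\sqrt{\log_2y}}&(\delta<\delta_0).
\end{cases}
\end{equation}
Schlitt \cite{S} has since found the order of magnitude when the prime factors
lie in a set of positive density. For $\cA=\mathbb N$, asymptotic formulas are
known for short intervals \cite[Chapter 2]{HT} and for long ones (see Haddad
\cite{Ha}). The work closest to ours is that of Green and Sawhney \cite{GS}.
They obtain an asymptotic formula, with a periodic factor, for the limiting
proportion of permutations fixing a $k$-set, and they announce one for the
unrestricted multiplication table. These problems correspond to $w<2$.

We replace \eqref{ford} by an asymptotic formula for every $w$, and we let $z$
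vary as well. Assume throughout that
\begin{equation}\label{range}
y<z,\qquad y\le\sqrt x,\qquad 3/2\le w\le\min(y,x/(2z)).
\end{equation}
For $z=2y$ this contains the range of \eqref{ford}. Set
\begin{gather*}
Z=\log z,\qquad \eta=\log(z/y),\qquad w_1=\max(w,z/y),\qquad
V(w)=\prod_{p\le w}\Big(1-\frac1p\Big),\\
K=\frac{\log(Z/\eta)}{\log2},\qquad L=\sum_{w_1<p\le z}\frac1p,\qquad
v=\frac L{\log2},\qquad u=K-v.
\end{gather*}
By Mertens' estimate $2^u\asymp(\log w_1)/\eta$, so $u$ is bounded below. The
symmetry $d\mapsto n/d$ enters through
\[
\cJ(x)=(\log y,\log z]\cup[\log(x/z),\log(x/y)),\qquad
\beta(x)=\frac{|\cJ(x)|}{2\eta}\in[\tfrac12,1].
\]
Finally, let $H_1$ be the number of unordered pairs $\{d,d'\}$ of $w$-rough
integers with $dd'\le x$ and at least one member in $(y,z]$, and put
\[
\cP(K,L)=e^{-2L}\sum_{0\le k\le K}\frac{(2L)^k}{k!}.
\]

\begin{thm}\label{main}
Let $x,y,z,w$ vary subject to \eqref{range}, with $y\to\infty$, and write
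$H=H(x,y,z;\cR_w)$. In {\rm(i)--(iii)} suppose that $z\le y^{1+o(1)}$, that is,
$K\to\infty$.
\begin{enumerate}
\item[(i)] If $K\ge(2-o(1))L$, then $H\sim\cP(K,L)H_1$.
\item[(ii)] If $K\le(2-c)L$ for a fixed $c>0$, and $u\to\infty$, then
\begin{equation}\label{mainformula}
H\sim2xV(w)\frac{e^{-L}L^{K-1}}{\Gamma(K+1)}
\sum_{j\in\mathbb Z}\big(-\Gamma(-s_j)\big)A_{\theta,\alpha}(s_j)B(s_j)e^{-2\pi ijK}.
\end{equation}
Here $\theta=K/v$, $\alpha=\max(2,\frac{\log x}Z)$,
$s_j=\frac{\log(\theta/\log2)+2\pi ij}{\log2}$, the continuous function
$A_{\theta,\alpha}(s)$ is defined in \eqref{defA}, and
\[
B(s)=u\int_0^1\beta(\lambda x)^s\,d\lambda\;
\prod_{p>w}\bigg\{\Big(1-\frac1p\Big)e^{(1-2^s)/p}\sum_{r\ge0}\frac{(r+1)^s}{p^r}\bigg\}.
\]
\item[(iii)] If $u=O(1)$, then \eqref{mainformula} holds with $\theta=1$ and
with $B(s)$ defined in \eqref{defB}.
\item[(iv)] If $(\log w,\log y,\log x)/Z\to(\alpha_0,\alpha_1,\alpha)$ with
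$\alpha_1<1$ and $\alpha\le\infty$, then $H\sim\Xi\,xV(w)$, where
$\Xi=\Xi(\alpha_0,\alpha_1,\alpha)>0$ is defined in \eqref{defXi}.
\end{enumerate}
In {\rm(ii)} and {\rm(iii)} the sum over $j$ is $\asymp1+|u|$.
\end{thm}

Every sequence satisfying \eqref{range} with $y\to\infty$ has a subsequence
falling under one of the four cases, so the whole range is covered.

\begin{remark}
Take $z=2y$, $w\to\infty$ and $x/y^2\to\infty$. If
$(\delta-\delta_0)\sqrt{\log_2y}\to r\in\mathbb R$, then (i) and \eqref{H1}
show that the phase transition in \eqref{ford} is Gaussian:
\[
H\sim\frac{e^{-2\gamma}x\log2}{\log^2w}\cdot
\frac1{\sqrt{2\pi}}\int_{-\infty}^{2r\sqrt{\log2}}e^{-t^2/2}\,dt.
\]
If $\delta\le\delta_0-c$, then (ii) and Stirling's formula give, with
$\theta=1/(1-\delta)$,
\begin{gather*}
H\sim C\,\frac{x\delta}{\sqrt{\log_2y}}(\log y)^{-\cE+\log(1-\delta)/\log2},\\
C=\frac{e^{-\gamma}}{1-\delta}\sqrt{\frac2{\pi\log2}}\,
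\sum_j\big(-\Gamma(-s_j)\big)A_{\theta,\alpha}(s_j)(\log2)^{s_j}(\log y)^{-2\pi ij/\log2}.
\end{gather*}
\end{remark}

\begin{remark}
The coefficients satisfy $|A(s_j)B(s_j)|\le A(s_0)B(s_0)$, so the Gamma factors
make the terms $j\ne0$ very small. We do not decide whether these terms
vanish, and our proof gives no rate of convergence.
\end{remark}

Let $M(N;\cR_w)$ be the number of distinct products of two $w$-rough integers
not exceeding $N$, and let $\Phi(N,w)=|\cR_w\cap[1,N]|$. The order of
$M(N;\cR_w)$ was found in \cite{FR}.

\begin{cor}\label{table}
Let $N\to\infty$ and $3/2\le w\le N/2$. Put $K=\frac{\log_2N}{\log2}$ and
$L=\sum_{w<p\le N}1/p$.
\begin{enumerate}
\item[(i)] If $K\ge(2-o(1))L$, then $M(N;\cR_w)\sim\frac12\Phi(N,w)^2\,\cP(K,L)$.
\item[(ii)] If $K\le(2-c)L$ and $w\to\infty$, then, with $\theta=(\log_2N)/L$,
\[
M(N;\cR_w)\sim2N^2V(w)\frac{\log_2w}{\log_2N}\,\frac{e^{-L}L^K}{\Gamma(K+1)}
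\sum_j\frac{\pi A_{\theta,2}(s_j)}{\sin\pi s_j}e^{-2\pi ijK}.
\]
\item[(iii)] If $w$ is fixed, then
$M(N;\cR_w)\sim C_w(K)N^2(\log N)^{-\cE}(\log_2N)^{-3/2}$, where $C_w$ is
positive, continuous and of period $1$.
\end{enumerate}
In particular, $M(N;\cR_w)\sim\frac12\Phi(N,w)^2$ if and only if
$(\log_2w-\delta_0\log_2N)/\sqrt{\log_2N}\to+\infty$.
\end{cor}

\begin{proof}
Suppose first that $\log w\gg\log N$. Two different factorizations of one entry
have the form $(g_1g_2)(g_3g_4)=(g_1g_3)(g_2g_4)$, where $g=\max(g_1,g_4)>w$ and
$w<\max(g_2,g_3)\le N/g$. The number of these coincidences is
\[
\ll\sum_{g\in\cR_w,\ g\le N}\frac g{\log N}\Big(\frac N{g\log N}\Big)^2
\ll\frac{N^2}{\log^3N}=o(\Phi(N,w)^2),
\]
which gives (i).

Now let $w=N^{o(1)}$. An integer $n$ is in the table exactly when it has a
divisor in $[n/N,N]$. For $n$ near $x=\lambda N^2$, with
$\eps\le\lambda\le1-\eps$, take $y=\lambda N$ and $z=N$, so that
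$\eta=\log(1/\lambda)$ and $\beta(x)=\frac12$. The local density of rough
entries obeys the bounds \eqref{sandwich}, and so it is given by \eqref{local1}
or \eqref{local2}, with $K-\log\eta/\log2$ in place of $K$. In (ii) this shift
multiplies the $j$th term by $\eta^{s_j}+o(1)$. Integrate over $\lambda$, using
$\int_0^1(\eta/2)^sd\lambda=2^{-s}\Gamma(1+s)$ and
$-\Gamma(-s)\Gamma(1+s)=\pi/\sin\pi s$. This produces the stated main terms as
$\eps\to0$.

Entries above $(1-\eps)N^2$ have a divisor in $(N/2,N]$, and so contribute a
proportion $O(\eps)$. Entries below $\eps N^2$ number at most
$\sum H(2^{-i}N^2,2^{-i-1}N,2^{-i}N;\cR_w)$, summed over $2^{-i}\le2\sqrt\eps$.
By Theorem \ref{main} for $2^i\le\sqrt N$, and trivially for larger $i$, this
is a proportion $O(\sqrt\eps)$. The last assertion follows from (i)--(iii) and
the central limit theorem.
\end{proof}

\subsection{Notation}
The letter $p$ denotes a prime, $\tau$ is the divisor function, and $P^+(n)$ is
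the largest prime factor of $n$, with $P^+(1)=1$. We write $\omega(r)$ for
Buchstab's function, extended by $\omega(r)=1/r$ for $0<r\le1$. For a subset of
$\mathbb R$, $|\cdot|$ is Lebesgue measure, and $\E[X;\cA]$ means
$\E[X1_{\cA}]$. To prove an asymptotic relation it suffices to prove it along
some subsequence of any given sequence, and we pass to subsequences freely.
Classical estimates for primes and for smooth and rough numbers are used
without comment; see \cite{T}.

\subsection{Heuristics}
The number $k$ of prime factors of $n$ in $(w_1,z]$ is nearly Poisson with mean
$L$. Write their logarithms as $Z2^{-\xi_i}$, so that the $\xi_i$ are uniform
on $[0,v]$. As in \cite{F}, a divisor in $(y,z]$ is likely only if the walk
$\#\{\xi_i\le j\}-j$ never falls far below $0$. Such a walk is high except near
its two ends. At the end with the large primes it determines the density
$\Lambda$ of the logarithms of divisors near $\cJ$. At the other end it
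determines a factor $\ell$ which measures the loss from clustering. One then
expects a divisor in $(y,z]$ with probability $1-\exp(-2^{k-K}\ell\Lambda)$.
The sum over $k$ is concentrated at $k\sim2L$ in (i), and at $k=K+O(1)$ in (ii)
and (iii).

This two-ended Poisson picture, and with it the shape of \eqref{mainformula},
is due to Green and Sawhney \cite{GS} in the setting of permutations. In their
problem the walk ends at bounded height. Ours ends at any height from $O(1)$ to
a multiple of $v$. We prove the Poisson law by taking weak limits and using
moments; a Poisson law for random subset sums in finite groups goes back to
Erd\H os and Hall \cite{EH}. The division of the primes into blocks, the sets
$\cU(n)$, and the bound for their measure in Lemma \ref{upper} are adapted from
\cite{F,FR}. No result of \cite{GS} is used.

\section{Preliminaries}

\subsection{The coefficients}
A \emph{configuration} is a locally finite set $\xi_1<\xi_2<\cdots$ in
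$(0,\infty)$. Let $b_j$ be the number of its points in the \emph{block}
$(j-1,j]$, and put $N_j=b_1+\dots+b_j$ and $S_j=N_j-j$. Under all our measures
the points are independent and uniform in their blocks once the counts $b_j$
are given. Let $\PP_\theta$ be the law of the Poisson process of rate $\theta$.

We use the standard construction of a walk conditioned to stay above a level
(compare \cite{BD}). For an integer $m\ge0$ and an event $\cA$ depending on
finitely many blocks, put
\begin{equation}\label{defnu}
\nu^\pm\big(\cA,\ \inf_j\pm S_j\ge-m\big)=
\lim_{T\to\infty}\E_1\big[m\pm S_T;\ \cA,\ \min_{j\le T}\pm S_j\ge-m\big].
\end{equation}
For the trivial event $\cA$, optional stopping shows that the expectation
increases to a positive limit $m+O(1)$, because the mean overshoot is bounded.
The Markov property then gives the limit for all $\cA$, and we get a finite
measure for each $m$. These measures are compatible, since the probability of
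staying above a fixed level up to time $T$ tends to $0$. They define
$\sigma$-finite measures $\nu^\pm$, carried by $\{\inf\pm S_j>-\infty\}$. By
\eqref{defnu}, splitting off the first $T$ blocks identifies $\nu^\pm$ with
$\PP_1\otimes\nu^\pm$. Set
\[
\nu_1=\nu^+,\qquad\nu_\theta=\frac{\PP_\theta}{2(\theta-1)}\quad(\theta>1).
\]

Put $t_i=2^{-\xi_i}$, and let $f$ be the density of $\sum e_it_i$, where the
$e_i$ are independent and uniform on $\{0,1\}$. The value of a density at a
point always means the derivative of the distribution function. Define
\[
\Lambda=f(1)+f(\alpha-1),\qquad
\Omega=e^\gamma\omega\Big(\alpha-\sum t_i\Big)\,1\Big[\alpha-\sum t_i>t_1\Big],
\]
with $\Lambda=f(1)$ and $\Omega=1$ when $\alpha=\infty$. For $\alpha\ge2$,
Lemmas \ref{limit} and \ref{density} show that $\Lambda$ exists
$\nu_\theta$-almost everywhere. Let
\begin{equation}\label{defA}
A_{\theta,\alpha}(s)=\int\Omega\Lambda^s\,d\nu_\theta\qquad(0<\Re s<1).
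\end{equation}

For $\xi>0$ let $p(\xi)$ be the least prime with
$\sum_{w_1<p\le p(\xi)}1/p\ge\xi\log2$. Then
$\log p(\xi)\asymp2^\xi\log w_1\asymp Z2^{\xi-v}$. Let
$q=\prod(p^r)^{n(p,r)}$, the product being over $p>w$ and $r\ge1$ with $r\ge2$
or $p\le w_1$. Here the $n(p,r)$ are Poisson of mean $1/(rp^r)$, independent of
each other and of everything else. Put
\[
\cU(n)=\bigcup_{d\mid n}(\cJ(x)-\log d),\qquad
a_T=q\prod_{\xi_i\le T}p(\xi_i),\qquad
\ell_T=\frac{|\cU(a_T)|}{2^{N_T+1}\eta}.
\]
Since $|\cU(np)|\le2|\cU(n)|$, the numbers $\ell_T$ decrease to a limit
$\ell(x)$. In Theorem \ref{main}(iii),
\begin{equation}\label{defB}
B(s)=\int_0^1\!\int\ell(\lambda x)^s\,d\nu^-\,d\lambda.
\end{equation}
Here and below an average over $q$ is understood in such integrals.

\subsection{Walks with a barrier}
Let $v\ge3$ and $J=\lfloor(v-1)/2\rfloor$. The \emph{grid points}
$0,1,\dots,J,v-J,\dots,v-1,v$ cut $[0,v]$ into blocks of length between $1$ and
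$3$. Under $\PP^k$ we place $k$ independent uniform points in $[0,v]$. Write
$\bb$ for the vector of block counts. Define $b_j,N_j,S_j$ as before, and
$b_j',N_j',S_j'$ by counting from the right end. Put
\[
\Delta=k-v,\qquad\|j\|=\min(j,v-j),\qquad
X_j=1+\sum_{i\le k}2^{-\operatorname{dist}(I_i,j)/2},
\]
where $I_i$ is the block containing $\xi_i$. Note that $S_{v-j}=\Delta-S'_j$.
Let $\cB_m$ be the event that $S_j\ge-m$ at all grid points.

The next estimate is Theorem 1 of \cite{FS}. Let $Q_n(a,l)$ be the probability
that the $i$th smallest of $n$ uniform points of $[0,1]$ is at least $(i-a)/l$
for every $i$. If $n\ge1$, $a>0$ and $a'=a+l-n>0$, then
$Q_n(a,l)=1-e^{-2aa'/n}+O((a+a')/n)$.

Consider a stretch of our walk of length $l$, containing $n$ points, and
starting and ending at heights $c,c'\ge0$ above a barrier. Reverse time, and
note that the walk falls by at most $3$ within a block. It follows that the
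probability $Q$ of respecting the barrier at the grid points satisfies
\begin{equation}\label{ballot}
Q=1-e^{-2cc'/n}+O\Big(\frac{1+c+c'}n\Big)\quad(n\ge1),\qquad
Q\ll\frac{(1+c)(1+c')}{1+l}.
\end{equation}
The second bound is trivial when $n<l/2$, as then $c\ge l/2$.

\begin{lem}\label{walk}
Fix an integer $r\ge0$. We have $\E^kX_0^r\ll_r(1+k/v)^r$. If $v/3\le k\le2v$,
$m,g\ge0$ and $R_m=(1+m)(1+m+|\Delta|)/v$, then for each grid point $j$,
\[
\E^k[X_j^r;\cB_m]\ll_rR_m,\qquad
\E^k[X_0^rX_j^r;\ \cB_m,\ S_j\le g-m]\ll_r\frac{R_m(1+g)^3}{(1+\|j\|)^{3/2}}.
\]
\end{lem}

\begin{proof}
Let $r=0$ and $k\asymp v$. The first displayed bound is \eqref{ballot}. In the
second, at most $g+1$ values of the binomial variable $N_j$ occur, each with
probability $\ll(1+\|j\|)^{-1/2}$. Given $N_j$, apply \eqref{ballot} on $[0,j]$
and on $[j,v]$, and use $(1+j)(1+v-j)\gg v(1+\|j\|)$.

For general $r$, expand the powers. Each term involves at most $2r$ points.
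After these are deleted, the other points are still independent and uniform,
they satisfy $\cB_{m+2r}$, and $S_j$ has not increased. Each deleted point can
be chosen in at most $k$ ways and carries a weight of mean $O(1/v)$. This proves
all three bounds.
\end{proof}

Call $\bb$ \emph{regular from $T_0$} if at each grid point with $\|j\|\ge T_0$
we have $S_j\ge\|j\|^{1/10}$, and the blocks adjacent to $j$ hold at most
$\|j\|^{1/20}$ points each. Call an infinite sequence \emph{regular} if
$S_j\ge j^{1/10}$ and $b_j\le j^{1/20}$ for all large $j$.

\begin{lem}\label{limit}
Let $v\to\infty$ and $k/v\to\theta\in[1,\log4]$. Fix an integer $m\ge0$. Let
$\cA$ and $\cA'$ prescribe the first $T$ counts from the left and from the
right, for a fixed $T$.
\begin{enumerate}
\item[(a)] If $\Delta\to\infty$, then
$\frac v{2\Delta}\PP^k(\cA,\cA',\cB_m)\to
\nu_\theta(\cA,\inf S_j\ge-m)\,\PP_\theta(\cA')$.
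\item[(b)] If $\lfloor\Delta\rfloor$ is constant and at least $-m$, then
\[
\tfrac v2\PP^k(\cA,\cA',\cB_m)\to
\nu^+(\cA,\inf S_j\ge-m)\,\nu^-(\cA',\sup S_j'\le m+\lfloor\Delta\rfloor).
\]
\end{enumerate}
In both cases, conditionally on $\cB_m$, the vector $\bb$ is regular from $T_0$
with probability $1-O(T_0^{-1/5})$, the constant depending on $m$ and on the
sequence. Hence $\nu_\theta$-almost every sequence is regular, and
$\sum_j2^{S_j}<\infty$ for $\nu^-$-almost every sequence.
\end{lem}

\begin{proof}
Fix $T'>T$. The first and last $T'$ counts converge, with all moments, to
independent Poisson variables of mean $\theta$. If $\theta>1$, Chernoff's bound
shows that $S_j<0$ for some $j\ge T'$ with probability exponentially small in
$T'$, and (a) follows.

If $\theta=1$, condition on these counts and apply \eqref{ballot} on
$[T',v-T']$, with $c=m+S_{T'}$ and $c'=m+\Delta-S'_{T'}$. For large $v$ we get
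$\frac v{2\Delta}Q=c+O(1)$ in (a), and $\frac v2Q=cc'+O(1+c+c')$ in (b). The
second bound in \eqref{ballot} justifies averaging over the counts. Now let
$T'\to\infty$. The main terms converge by \eqref{defnu}. The errors tend to
$0$, since each contains the probability that a mean zero walk stays above a
fixed level up to time $T'$.

In particular $\PP^k(\cB_m)\gg R_m$. Sum the displayed bounds of Lemma
\ref{walk} over $\|j\|\ge T_0$, the first with $r=40$ and Markov's inequality,
the second with $r=0$ and $g=m+\|j\|^{1/10}$. This gives the regularity of
$\bb$, which passes to the limit measures.
\end{proof}

\subsection{The large primes}
Fix a regular sequence $(b_j)$. Let $f_T$ be the density of
$\sum_{\xi_i>T}e_it_i$, and put
\[
\bt=(t_i)_{i\le N_T},\qquad F_T(r)=2^{-N_T}\big(f_T(1-r)+f_T(\alpha-1-r)\big).
\]
Choose $T_1$ with $N_{T_1}\ge1$ and $\sum_{j>T_1}b_j2^{1-j}<\frac12$, and let
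$T\ge T_1$. If $\ee\in\{0,1\}^{N_T}$ and $\ee\cdot\bt>\frac12$, then $\ee$ uses a
point from the first $T_1$ blocks. Integrating over that point first, we find
that for $g\ge0$ vanishing on $[0,\frac12]$,
\begin{equation}\label{eval}
\E\sum_{\ee}g(\ee\cdot\bt)\ll2^{T_1}2^{N_T}\int g.
\end{equation}
Regard an $r$-tuple of vectors in $\{0,1\}^{N_T}$ as the rows of a matrix. Call
it \emph{generic} if all $2^r$ possible columns occur.

\begin{lem}\label{density}
Let $2\le\alpha\le\infty$. Almost surely the densities $f_T$ and the number
$\Lambda$ exist, and $\Lambda=\sum_\ee F_T(\ee\cdot\bt)$ for $T\ge T_1$. We have
$\E\Lambda<\infty$. For each fixed $r$,
\[
W_{r,T}:=\sum_{(\ee_1,\dots,\ee_r)\text{ not generic}}\ \prod_{i\le r}F_T(\ee_i\cdot\bt)
\longrightarrow0
\]
in probability as $T\to\infty$.
\end{lem}

\begin{proof}
For $\xi$ uniform in the $j$th block, integration by parts gives
$\E\cos^2(\zeta2^{-\xi}/2)=\frac12+O(2^j/|\zeta|)$. Let $\phi$ be the
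characteristic function of $\sum_{\xi_i>T}e_it_i$, where up to $R$ of the $e_i$
may be given prescribed values. Prescribing a value removes one factor from
$|\phi|$, and within the first $n$ blocks the removed points can be chosen in
$n^{O(R)}$ ways. Thus for large $n$ and $2^n\le|\zeta|<2^{n+1}$,
\begin{equation}\label{fourier}
\E|\phi(\zeta)|^2\le n^{O(R)}2^{N_T-N_n}\exp\Big(O\Big(\sum_{j\le n}b_j2^{j-n}\Big)\Big)
\ll2^{-n-\frac12n^{1/10}},
\end{equation}
uniformly in the prescribed indices. By Plancherel's theorem $f_T$ exists and
lies in $L^2$. The function $F_T$ vanishes on $[0,\frac12]$. For $\ee\ne0$ the
variable $\ee\cdot\bt$ is absolutely continuous and independent of $f_T$. So
almost surely all the values $F_T(\ee\cdot\bt)$ exist, and their sum is
$\Lambda$. By \eqref{eval}, $\E\Lambda<\infty$.

The weights $F_T(\ee\cdot\bt)$ are consistent as $T$ grows, so they define a
measure $\mu$ of mass $\Lambda$ on $\{0,1\}^{\mathbb N}$. Fix
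$\mathbf c\in\{0,1\}^R$, and let $f^{(i)}$ be the density obtained from
$f_{T_1}$ by prescribing $(e_{i+1},\dots,e_{i+R})=\mathbf c$. As $i\to\infty$
its Fourier transform tends to that of $f_{T_1}$, uniformly on compact sets. By
\eqref{fourier}, $\E\|f^{(i)}-f_{T_1}\|_2^2\to0$. Both densities are supported
in $[0,\frac12]$, so \eqref{eval} with $T=T_1$ shows that
\[
\mu\{(e_{i+1},\dots,e_{i+R})=\mathbf c\}\to2^{-R}\Lambda\quad\text{in mean}.
\]
Therefore the $\mu^{\otimes r}$-measure of the tuples which omit some column in
these $R$ places tends in probability to a limit not exceeding
$2^r(1-2^{-r})^R\Lambda^r$. This measure bounds $W_{r,T}$ once $N_T\ge i+R$, and
$R$ is arbitrary.
\end{proof}

\subsection{The small primes}
\begin{lem}\label{small}
Put $\varpi_j=2^{-u-j}+w_1^{-c2^j}$, where $c>0$ is a small absolute constant.
\begin{enumerate}
\item[(a)] $\E\ell_0^2\ll1$ and $\E q^{1/(4+4\eta)}\ll1$.
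\item[(b)] Let $\xi$ be uniform in a block with endpoint $j$, and let
$\mathcal W$ be a finite union of intervals of length at least $\eta/2$. Then
$\PP(\log p(\xi)\in\mathcal W)\ll\varpi_j|\mathcal W|/\eta$.
\item[(c)] Given the block counts,
$\E(\ell_T-\ell_{T'})\ll\sum_{T<j\le T'}2^{N_j}\varpi_j$.
\end{enumerate}
In {\rm(b)} and {\rm(c)} the blocks may have any lengths in $[1,3]$, and $j$
runs over their endpoints.
\end{lem}

\begin{proof}
Write $q=q_1q_2$, where $q_1$ collects the factors with $r=1$. Then
$\ell_0\le\tau(q_2)(1+\eta^{-1}\log q_1)$, and $q_1=1$ unless $w_1=e^\eta$. The
Poisson generating function gives
$\E q_1^{1/\eta}\le\exp\sum_{p\le e^\eta}(p^{1/\eta}-1)/p\ll1$. In the same way
$\E\tau(q_2)^2\ll1$ and $\E q_2^{1/4}\ll1$. This proves (a).

By the Brun--Titchmarsh inequality, the sum of $1/p$ over primes $p\ge P$ with
$\log p$ in an interval of length $\eta$ is $\ll\eta/\log P+P^{-1/2}$. This
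gives (b).

Let $\cU$ be the set formed from $q$ and the first $i-1$ primes, taken block by
block, so that $|\cU|\le2^i\eta\ell_0$. Adjoining the next prime $p$ lowers the
normalized measure by $|\cU\cap(\cU-\log p)|/(2^{i+1}\eta)$. By (b), the mean of
this over $p$ is $\ll\varpi_j|\cU|^2/(2^i\eta^2)\le2^i\varpi_j\ell_0^2$. Sum
over $i$ and use (a).
\end{proof}

\begin{lem}\label{positive}
Fix $0<\sigma<1$. Then $A_{\theta,\alpha}(\sigma)>0$ for $\alpha\ge2$, and
$\int\ell(x)^\sigma d\nu^-\gg1$ uniformly in $x,y,z,w$.
\end{lem}

\begin{proof}
Take a set of regular sequences of positive $\nu_\theta$-measure on which
$\sum b_j2^{-j}$ is bounded. Prefix to them the counts $1,1,0,\dots,0$, with so
many zeros that $\sum_{i\ge3}t_i<0.05$. The new set has positive measure. If
$0.55<t_1<0.6$, then $\Omega>0$. Moreover $1-t_1-t_2$ sweeps out the support of
$f_2$ as $t_2$ runs over $(\frac14,\frac12)$. So $\Omega\Lambda>0$ on a set of
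positive measure.

Similarly, take a set of positive $\nu^-$-measure on which $\sum2^{S_j}$ is
bounded, and prefix a large fixed number of empty blocks. Since
$\varpi_j\ll2^{-j}$, Lemma \ref{small}(c) gives $\E(\ell_0-\ell(x))\le\frac18$
for these counts. As $\ell_0\ge\frac12$, we have $\ell(x)\ge\frac14$ with
conditional probability at least $\frac12$.
\end{proof}

\section{Local-to-global estimates}

In this section $\eta\ge Z^{-4}$, and $x$ need not satisfy \eqref{range}. Put
$h=Z^{-5}$, $H(x)=H(x,y,z;\cR_w)$ and $D(x)=(H(x+hx)-H(x))/(hx)$. Interchanging
summation and integration gives
\begin{equation}\label{integrate}
H(x)=(1+O(h))\,x\int_0^1D(\lambda x)\,d\lambda+O(hxD(x)).
\end{equation}

Let $k$ be Poisson of mean $L$, place $k$ uniform points in $[0,v]$, and put
\[
a=q\prod_{i\le k}p(v-\xi_i).
\]
Thus the large primes are at the left end of $[0,v]$, and from now on $a_T$ and
$\ell_T$ are formed from the right end. For $w<p\le z$, the exponent of $p$ in
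$a$ has generating function $\exp\sum_r(X^r-1)/(rp^r)=(1-1/p)/(1-X/p)$. So for
$n$ composed of primes in $(w,z]$,
\begin{equation}\label{law}
\PP(a=n)=(1+O(1/z))\frac{V(z)}{V(w)\,n}.
\end{equation}
Put $\Omega^\pm=e^\gamma\omega(\log(x/a)/Z)$ if $x/a\ge e^{\sqrt Z}$ and
$P^+(a)\le\min(z,2^{\pm1}x/a)$, and $\Omega^\pm=0$ otherwise.

For $n>1$, let $a(n)$ be obtained from $n$ by removing all prime factors
exceeding $z$ or, if there are none, one copy of $P^+(n)$.

\begin{lem}\label{model}
Uniformly for $x\ge\max(w,\sqrt z)$ and for functions $F\ge0$,
\[
(1+o(1))\E[\Omega^-F(a)]\le\frac1{hxV(w)}
\sideset{}{'}\sum_{\substack{x<n\le x+hx\\n\in\cR_w}}F(a(n))
\le(1+o(1))\E[\Omega^+F(a)].
\]
The dash omits the $n$ with $a(n)>xe^{-\sqrt Z}$. These have
$P^+(n)\le2e^{\sqrt Z}$, and number $O(xe^{-c\sqrt Z})$. Also
$\E(\Omega^+)^2\ll1$.
\end{lem}

\begin{proof}
Given $a(n)=a$, the cofactor $n/a$ is either a prime at least $P^+(a)$ or a
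composite $z$-rough number. For $t\ge e^{\sqrt Z}$, the number of integers in
$(t,t+ht]$ which are prime or $z$-rough is $\sim ht\,\omega(\log t/Z)/Z$. This
follows from the fundamental lemma of the sieve when $\log t/Z\to\infty$, and
otherwise from the prime number theorem, applied to the largest prime factor.
The inequalities now follow from \eqref{law} and $V(z)\sim e^{-\gamma}/Z$. The
omitted $n$ are counted by $\Psi(x,t)\ll xe^{-\log x/(2\log t)}$.

If $\Omega^+>2r\ge8$, then $a>z^{1/4}$ and $P^+(a)\le2z^{1/r}$. By Rankin's
method this has probability $\ll e^{-r/4}$, which gives the last claim.
\end{proof}

In any factorization $n=dd'$ with $d\le z$, one of $d,d'$ divides $a(n)$. Hence
$n$ has a divisor in $(y,z]$ if and only if $a(n)$ has a divisor in
$(y,z]\cup[n/z,n/y)$. Define $\cJ^\pm$ by lengthening or shortening both
intervals of $\cJ(x)$ by $h$ at each end, and define $\cU^\pm$ accordingly. For
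$x<n\le x+hx$, our condition is implied by $0\in\cU^-(a(n))$ and implies
$0\in\cU^+(a(n))$.

For the rest of this section and in the next, let $\eta=o(Z)$, $v\ge3$ and
$x\ge z^{3/2}$. Put
\[
Y^\pm=\Omega^\pm\,1[0\in\cU^\pm(a),\ q\le z^{1/4}],\qquad
\pi_k^\pm=\E^kY^\pm,\qquad\kappa=2^{k-K}=2^{\Delta-u}.
\]
By Lemma \ref{small}(a), $\PP(q>z^{1/4})\ll e^{-Z/(16+16\eta)}$. Since
$2^K=Z/\eta\le Z^5$, Lemma \ref{model} gives
\begin{equation}\label{sandwich}
(1+o(1))\sum_k\frac{e^{-L}L^k}{k!}\pi_k^-\le\frac{D(x)}{V(w)}
\le(1+o(1))\sum_k\frac{e^{-L}L^k}{k!}\pi_k^++O\big(e^{-c2^{K/10}}\big).
\end{equation}
Our main terms will be at least $e^{-O(K)}$, so the last term is negligible.

\begin{lem}\label{upper}
For every $k$,
\begin{equation}\label{crude}
\E[Y^\pm\mid\bb,q]\ll\ell_0X_0^6\min(1,\kappa),\qquad
\pi_k^\pm\ll(1+k/v)^6\min(1,\kappa).
\end{equation}
If $v/3\le k\le2v$ and $m\ge0$ is an integer, then
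\begin{align}
\E^k[Y^\pm;\cB_m\setminus\cB_{m-1}]&\ll R_m\min(\kappa,2^{-m}),\label{shell}\\
\pi_k^\pm&\ll\frac{1+|u|}v(1+|\log\kappa|)^3\min(1,\kappa).\label{fine}
\end{align}
\end{lem}

\begin{proof}
If $Y^+\ne0$, then some subset of the $k$ primes, together with a divisor of
$q$, has its logarithm in $\cJ^+$. The product of this subset is at least
$z^{1/5}$. Let its largest prime $p$ come from the block with left endpoint
$j$. Then $Z\ll Z2^{-j/2}X_0$, so $2^j\ll X_0^2$. It follows that
$\Omega^+\ll X_0^2$, and that only $O(X_0^2)$ points can play the role of $p$.
This already proves the first bound when $k>\sqrt Z$, since then $\kappa\ge1$.

If $k\le\sqrt Z$, then $Z2^{-j}\gg\sqrt Z$, and so $\varpi_{v-j}\ll2^j\eta/Z$.
We need $\log p\in\cU^+(a/p)$, and Lemma \ref{small}(b) gives
\[
\E[Y^+\mid\bb,q]\ll X_0^6\,Z^{-1}\max|\cU^+(a)|,
\]
the maximum being over all $a$ with the given $\bb$ and $q$. The set $\cU^+(q)$
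is covered by $O(\ell_0)$ intervals of length $\eta$, and $\eta\ll Z2^{-v}$. For
any grid point $j$, the logarithms of the primes to the right of $j$ have sum
$O(Z2^{-j}X_j)$. Hence $|\cU^+(a)|\ll\ell_0\min(2^k\eta,2^{N_j}Z2^{-j}X_j)$, and
\[
\E[Y^+\mid\bb,q]\ll\ell_0X_0^6\min(1,\kappa,2^{S_j}X_j).
\]
With Lemma \ref{walk} this gives \eqref{crude}. On $\cB_m\setminus\cB_{m-1}$
some $S_j$ is less than $1-m$. Summing the last bound of Lemma \ref{walk} over
$j$, with $g=1$, gives \eqref{shell}. Summing over $m$ gives \eqref{fine}.
\end{proof}

\section{Proof of Theorem \ref{main}: the Poisson law}

Call a sequence of parameters $x,y,z,w,k$ \emph{admissible} if
\[
Z^{-4}\le\eta=o(Z),\quad v\to\infty,\quad\frac{\log x}Z\to\alpha\in[2,\infty],
\quad\frac kv\to\theta\in[1,\log4],\quad\kappa\to\kappa_0<\infty,
\]
and one of the following holds. In each case we define a function $\ell^\circ$
of $q$ and of an infinite configuration.
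\begin{enumerate}
\item[(A1)] $\Delta\to\infty$, $w\to\infty$ and $\beta(x)$ converges. Put
$\ell^\circ=\lim\beta(x)$.
\item[(A2)] $\Delta\to\infty$, $w$ is fixed, and $x/yz$ has an irrational or
infinite limit. Put $\ell^\circ=\lim_T\tau(a_T)2^{-N'_T}$, a decreasing limit.
\item[(B)] $\lfloor\Delta\rfloor$ is constant and $\kappa_0>0$. Put
$\ell^\circ=\ell(x)$.
\end{enumerate}
In (A1) and (A2) we have $u\to\infty$, so $\eta=o(\log w)$ and $w_1=w$. In (B),
$u$ is bounded. Put $\psi(r)=(1-e^{-\kappa_0r})/\kappa_0$, with $\psi(r)=r$ if
$\kappa_0=0$. Then $0\le\psi'\le1$.

\begin{lem}\label{quenched}
Along an admissible sequence let vectors $\bb$ be given, all regular from a
fixed $T_0$, such that each $b_j$ and each $b_j'$ is eventually constant. Then
\[
\kappa^{-1}\E[Y^\pm\mid\bb]=\E\,\Omega\psi(\ell^\circ\Lambda)+o(1).
\]
Here $(\Omega,\Lambda)$ and $\ell^\circ$ are independent, and are formed from
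the limiting sequences $(b_j)$ and $(b_j')$ respectively.
\end{lem}

\begin{proof}
Realize all terms of the sequence on one probability space, using the points of
the limiting configurations in the blocks whose counts have stabilized. Fix
large $R$ and $T$. Constants $C$ may depend on the sequence, but not on $R$, $T$
or $y$. Since the largest point $t_1$ is bounded below, we have
$\Omega,\Omega^\pm\le C$. By \eqref{crude}, Lemma \ref{small}(a) and Lemma
\ref{density}, we may restrict to
\begin{equation}\label{trunc}
\ell_0\le R,\qquad\log q\le R(1+\eta),
\end{equation}
at a cost of $C/R$ in both $\kappa^{-1}\E[Y^\pm\mid\bb]$ and
$\E\,\Omega\psi(\ell_T\Lambda)$.

\medskip\noindent\emph{Step 1: the target set.}
Put $N=N_T$. Let $a^*$ be $a$ with the $N$ primes of the first $T$ blocks
removed. Let $d$ run over the subset products, with multiplicity, of the primes
with $T<\xi_i<v-T$, and put
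\[
U=Z^{-1}\cU(a^*),\qquad F=\sum_d1_{Z^{-1}(\cU(a_T)-\log d)}.
\]
Then $1_U\le F$, and with $\ell^*=\ell_{v-T}$ we have
\begin{equation}\label{masses}
\int F=2^{1-N}\kappa\ell_T,\qquad|U|=2^{1-N}\kappa\ell^*.
\end{equation}
Regularity gives $N'_j\le Cj^2$ and
$2^{N_j'-u-j}=\kappa2^{-S_{v-j}}\le\kappa2^{-\|j\|^{1/10}}$ for $T<j\le v-T$. By
Lemma \ref{small}(c),
\begin{equation}\label{loss}
\E(\ell_T-\ell^*)\to0\quad(T\to\infty),\quad\text{uniformly in }y.
\end{equation}

For large $T$ we have $\log a^*<Z/3$, so $U$ and its small perturbations miss
$[0,\frac12]$. Let $\chi_y(\bt)$ be the indicator that $\ee\cdot\bt\in U$ for
some nonzero $\ee\in\{0,1\}^N$. By the prime number theorem,
$\log p(v-\xi_i)=Zt_i+o(h)$ for $i\le N$. Moving the endpoints of $\cJ$ by
$O(h)$ alters $U$ within a set of measure $O(|U|h/\eta)=o(\kappa)$. So we may
replace $Y^\pm$ by $\Omega^\pm\chi_y$, with an error $o(\kappa)$ in the
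expectation $\E_\bt$ over $\bt$.

\medskip\noindent\emph{Step 2: weak limits.}
Put $\Theta_T=0$ if $\kappa_0=0$, and otherwise
\[
\Theta_T=\frac1{\kappa_0}\min\bigg(1,\ \inf_{r\ge1}\Big(\frac{2(\kappa_0R\Lambda)^r}{r!}
+C_r\sum_{i\le r}(\kappa_0R)^iW_{i,T}\Big)\bigg),
\]
where $C_r$ depends only on $r$. By Lemma \ref{density}, $\E\Theta_T\to0$ as
$T\to\infty$. Fix all the randomness except $\bt$, outside a null set. We claim
that, as $y\to\infty$ through the terms satisfying \eqref{trunc},
\begin{equation}\label{claim}
\limsup\Big(\big|\kappa^{-1}\E_\bt\Omega^\pm\chi_y-\E_\bt\Omega\psi(\ell_T\Lambda)\big|
-C(\ell_T-\ell^*)\Big)\le C\,\E_\bt\Theta_T.
\end{equation}

Pass to a subsequence attaining the upper limit, along which $\ell_T\to l$,
$\ell^*\to l^*$, and the measures $\kappa^{-1}1_U(r)\,dr$ converge vaguely. As
$\log a_T=o(Z)$, the set $Z^{-1}\cU(a_T)$ concentrates at $1$ and $\alpha-1$,
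in equal parts if $\alpha>2$. By regularity, the distribution of $(\log d)/Z$
tends to $f_T(r)\,dr$. Hence $F/\kappa\to lF_T$ vaguely. The limit of
$\kappa^{-1}1_U$ therefore has a density $g$, and by \eqref{masses},
\[
0\le g\le lF_T,\qquad\int(lF_T-g)\le2^{1-N}(l-l^*).
\]
Put $\Lambda'=\sum_\ee g(\ee\cdot\bt)$. By \eqref{eval},
\begin{equation}\label{deficit}
0\le\Lambda'\le l\Lambda,\qquad\E_\bt(l\Lambda-\Lambda')\le C(l-l^*).
\end{equation}

In Step 3 we show that, along a further subsequence,
$\kappa^{-1}\chi_y(\bt)\,d\bt$ converges vaguely to $\chi(\bt)\,d\bt$, where
\begin{equation}\label{chi}
|\chi-\psi(\Lambda')|\le\Theta_T\quad\text{almost everywhere}.
\end{equation}
The functions $\Omega^\pm$ of $\bt$ are bounded, and they converge to $\Omega$
locally uniformly off the closed null set where $\alpha-\sum t_i=t_1$. Thus
$\kappa^{-1}\E_\bt\Omega^\pm\chi_y\to\E_\bt\Omega\chi$, and \eqref{claim}
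follows from \eqref{deficit} and \eqref{chi}.

\medskip\noindent\emph{Step 3: moments.}
Let $\Sigma_i$ be the sum of $1_U(\ee_1\cdot\bt)\cdots1_U(\ee_i\cdot\bt)$ over
ordered $i$-tuples of distinct nonzero vectors. Bonferroni's inequalities state
that
\begin{equation}\label{bonf}
\Big|\chi_y-\sum_{1\le i<r}(-1)^{i-1}\frac{\Sigma_i}{i!}\Big|\le\frac{\Sigma_r}{r!}.
\end{equation}
Two distinct nonzero vectors in $\{0,1\}^N$ are linearly independent, so
$\E_\bt\Sigma_2\ll_T|U|^2$. If $\kappa_0=0$, then \eqref{bonf} with $r=2$ gives
$\chi=\Lambda'$, as required.

Let $\kappa_0>0$. Then $1_U\to\kappa_0g$ weak-$*$ in $L^\infty$, and we may
assume that $\chi_y$ and all the $\Sigma_i$ converge weak-$*$ too. If
$\ee_1,\dots,\ee_i$ are linearly independent, then
\[
\prod_{n\le i}1_U(\ee_n\cdot\bt)\longrightarrow\kappa_0^i\prod_{n\le i}g(\ee_n\cdot\bt)
\quad\text{weak-}*.
\]
To see this, make a linear change of variables and test against products of
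functions of one variable. Generic tuples are linearly independent. So their
contribution to $\Sigma_i$ tends to
$(\kappa_0\Lambda')^i+O((\kappa_0R)^iW_{i,T})$. The independent tuples which are
not generic contribute at most $(\kappa_0R)^iW_{i,T}$ in the limit.

In a dependent tuple, choose a maximal independent subtuple, of size $i'<i$.
This subtuple is not generic. Indeed, if it were, and if
$\sum c_n\ee_n\in\{0,1\}^N$, then every subset sum of the $c_n$ would be $0$ or
$1$. So its span would contain no further nonzero vector of $\{0,1\}^N$. In any
case the span contains at most $2^{i'}$ vectors of $\{0,1\}^N$, so each subtuple
arises from $O_i(1)$ tuples. The dependent tuples therefore contribute
$O_i(\sum_{i'<i}(\kappa_0R)^{i'}W_{i',T})$ in the limit. Weak-$*$ limits
preserve inequalities. Comparing \eqref{bonf} with the Taylor expansion of
$1-e^{-\kappa_0\Lambda'}$, we obtain \eqref{chi}.

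\medskip\noindent\emph{Step 4: conclusion.}
For fixed $R$ and $T$ the quantities in \eqref{claim} are bounded above, so
Fatou's lemma allows us to average it. With \eqref{loss}, letting $T\to\infty$
and then $R\to\infty$, we get
\[
\lim_{T\to\infty}\limsup_{y\to\infty}
\big|\kappa^{-1}\E[Y^\pm\mid\bb]-\E\,\Omega\psi(\ell_T\Lambda)\big|=0.
\]
It remains to see that $\limsup_y\E|\ell_T-\ell^\circ|\to0$ as $T\to\infty$. In
case (B) this is Lemma \ref{small}(c), since $S_j'\le\Delta-j^{1/10}+1$ for
$j\ge T_0$. In case (A1), $q=1$ with probability $1-o(1)$ and $\varpi_j\to0$ for
each $j$, so $\E|\ell_T-\beta(x)|\to0$ by Lemma \ref{small}. In case (A2) we
have $\eta\to0$, and the law of $a_T$ does not depend on $y$. By the hypothesis
on $x/yz$, for each fixed $n$ the $2\tau(n)$ intervals making up $\cU(n)$ are
eventually disjoint. So $\ell_T\to\tau(a_T)2^{-N'_T}$, and we conclude by
dominated convergence, all these quantities being at most $\tau(q)$.
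\end{proof}

\begin{lem}\label{annealed}
Take an admissible sequence with $\kappa_0>0$ or $\theta>1$. Then
\begin{align*}
\frac v{2\Delta\kappa}\pi_k^\pm&=\iint\Omega\psi(\ell^\circ\Lambda)\,d\nu_\theta\,d\PP_\theta+o(1)
&&\text{in cases {\rm(A1)} and {\rm(A2)}},\\
\frac v{2\kappa}\pi_k^\pm&=\iint\Omega\psi(\ell^\circ\Lambda)\,d\nu^+d\nu^-+o(1)
&&\text{in case {\rm(B)}},
\end{align*}
where the second measure governs $\ell^\circ$. The integrals are finite. If
$\kappa_0>0$ they are $\ll(1+|\log\kappa_0|)^3\min(1,1/\kappa_0)$, the constant
in case {\rm(B)} depending on the bound for $u$.
\end{lem}

\begin{proof}
Fix $m$ and condition on $\cB_m$. Let $T_0$ be the least integer from which
$\bb$ is regular. By Lemma \ref{limit}, the triple $((b_j),(b_j'),T_0)$ is
tight, and its first two components have the limiting law described there. By
Skorokhod's representation theorem we may assume, along a subsequence, that the
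triple converges almost surely. Lemma \ref{quenched} then applies almost surely.

The variables $\kappa^{-1}\E[Y^\pm\mid\bb]$ are $\ll X_0^6$, so they are
uniformly integrable by Lemma \ref{walk}. In case (B), where the main term
varies with $y$, that term is dominated by $\Omega1[\Lambda>0]/\kappa_0$. This
is integrable, because $\Lambda>0$ forces $\sum t_i\ge1$ and hence
$\Omega\ll X_0^2$. We obtain both formulas with the left side restricted to
$\cB_m$, and the integrals restricted to the barrier events of Lemma
\ref{limit}.

Now let $m\to\infty$. On the left, the complement of $\cB_m$ is negligible. This
follows from \eqref{shell} if $\kappa_0>0$. If $\theta>1$ it follows from
\eqref{crude} and Cauchy's inequality, since
$\PP^k(\cB_m)\to\PP_\theta(\inf S_j\ge-m)$, which tends to $1$. In cases (A1)
and (A2) the integrand does not depend on $y$. Monotone convergence finishes
the proof, and the bounds come from \eqref{crude} and \eqref{fine}.

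In case (B) the tails of the integral must be bounded uniformly. Let $I_m$ be
the restricted integral at a given term of the sequence. Freeze the values of
$w$ and $\eta$ at that term, and form a new admissible sequence with these
values and with the same $\alpha$ and $\lfloor\Delta\rfloor$. As
$2^u\asymp(\log w_1)/\eta$, this changes $\kappa$ by a bounded factor. Moving
the two intervals of $\cJ$ relative to each other changes $\ell(x)$ by a factor
of at most $2$. So the integrand changes by a bounded factor. The restricted
formula for the new sequence, together with \eqref{shell}, gives
\[
I_m-I_{m-1}\ll(1+m)(1+m+|\Delta|)\min(1,2^{-m}/\kappa_0)
\]
with an absolute constant. Summing over $m$ completes the proof.
\end{proof}

\begin{lem}\label{cont}
The function $A_{\theta,\alpha}(s)$ is finite and continuous for
$1\le\theta\le\log4$, $2\le\alpha\le\infty$ and $0<\Re s<1$. If $u=O(1)$ and
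$0<\sigma<1$ is fixed, then $\int\ell(x)^\sigma d\nu^-\ll1$.
\end{lem}

\begin{proof}
Put $G_{\theta,\alpha}(\kappa)=\int\Omega(1-e^{-\kappa\Lambda})\,d\nu_\theta$.
Every triple $(\theta,\alpha,\kappa_0)$ with $\kappa_0>0$ arises from a sequence
of type (A1) with $z=2y$ and $\beta(x)=1$. Along every such sequence,
$v\pi_k^+/(2\Delta)\to G_{\theta,\alpha}(\kappa_0)$. Given a convergent sequence
of triples, choose a sufficiently late term from the sequence of each. The
chosen terms form a sequence of the same type for the limiting triple. Hence $G$
is continuous in all three variables.

Now $\int_0^\infty(1-e^{-\kappa r})\kappa^{-s-1}d\kappa=-\Gamma(-s)r^s$. So the
first claim follows from the bound in Lemma \ref{annealed} by dominated
convergence. In case (B) the same identity bounds
$A_{1,\alpha}(\sigma)\int\ell(x)^\sigma d\nu^-$, and the first factor is
positive.
\end{proof}

\section{Proof of Theorem \ref{main}: summation}

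\subsection{Simple cases}
We start with part (iv). Let $t_1>t_2>\cdots$ be the points of a Poisson process
of intensity $dt/t$ on $(\alpha_0,1]$, with $t_1=0$ if there are none. Let
$\mathcal S$ be the compact set of their subset sums, define $\Omega$ as before,
and put
\begin{equation}\label{defXi}
\Xi=\E\big[\Omega;\ \mathcal S\text{ meets }(\alpha_1,1)\cup(\alpha-1,\alpha-\alpha_1)\big].
\end{equation}
By \eqref{range}, $\alpha_0\le\min(\alpha_1,\alpha-1)$. Configurations made up
of a point $\min(t,\alpha-t)$, with $\alpha_1<t<1$, and of other points with a
very small sum, show that $\Xi>0$.

By \eqref{law} and Mertens' estimates, the numbers $(\log p)/Z$ for the prime
factors of $a$ converge in law to $(t_i)$, in the space of summable sequences.
Almost surely $\mathcal S$ is covered by at most $2^{j\log2+o(j)}$ intervals of
length $2^{-j+o(j)}$, so it has measure zero. Integrating over one of the large
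points, we see that $\mathcal S$ almost surely misses any given positive number.
If an interval in \eqref{defXi} has endpoint $0$, then $\alpha_0=0$ and
$\mathcal S$ almost surely meets that interval. Thus the integrand in
\eqref{defXi} is almost surely continuous. Lemma \ref{model} gives
$D(\lambda x)\sim\Xi V(w)$ for fixed $\lambda>0$, and $D(x')\ll V(w)$ for
$x'\ge\max(w,\sqrt z)$. Part (iv) follows from \eqref{integrate}.

\medskip
Next suppose that $\eta\le Z^{-4}$. We are then in case (i), with
$\cP(K,L)\to1$. Let $d,d'$ run over $\cR_w\cap(y,z]$. We have
\[
\sum_d\Phi(x/d,w)-\sum_{d\ne d'}\frac{x\,(d,d')}{dd'}\le H\le H_1\le\sum_d\Phi(x/d,w),
\]
and $\Phi(x/d,w)\gg x/(dZ)$. For $g\mid d$, at most $(z-y)/g$ of the $d'\ne d$
are multiples of $g$. So the relative error is $O(\eta Z\bar\tau)$, where
$\bar\tau$ is the mean of $\tau(d)$. If $z-y\le y^{9/10}$, use
$\bar\tau\le y^{o(1)}$. Otherwise $(y,z]$ contains $\gg(z-y)/Z$ primes by
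Ingham's theorem, and $\sum_d\tau(d)\ll(z-y)Z$, so $\bar\tau\ll Z^2$. In both
cases $H=(1+o(1))H_1$.

\medskip
Thirdly, suppose that $Z^{-4}\le\eta=o(Z)$ and $v=O(1)$. Then $w_1=w$,
$\log w\gg Z$, $\Omega^+\ll1$ and $\cP(K,L)\to1$. Pairs containing a prime of
$(y,z]$ give $H_1\gg x\eta/Z^2$. Two different pairs with the same product $n$
give two different divisors of $a(n)$ with logarithms in $\cJ^+$. Apply Lemma
\ref{model} at each $x'\in[z^{3/2},x]$, with $F(a)$ the number of such pairs of
divisors. The event $q>1$ contributes $O(w^{-1/2})$ to $\E F(a)$. Of two
different subsets of the $k$ primes, one contains a prime missing from the
other. So both have their logarithms in $\cJ^+$ with probability
$\ll(\eta/(ZL))^2$, and
\[
\E F(a)\ll w^{-1/2}+\sum_{k\ge2}\frac{(4L)^k}{k!}\Big(\frac\eta{ZL}\Big)^2
\ll\frac{\eta^2}{Z^2}.
\]
Hence $0\le H_1-H\ll x\eta^2/Z^3+z^{3/2}Z=o(H_1)$.

\medskip
We may now assume that $Z^{-4}\le\eta=o(Z)$ and $v\to\infty$. Pass to a
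subsequence along which $(\log x)/Z$, $x/yz$ and the fractional part of $K$ have
limits, possibly infinite, and $w$ is fixed or tends to infinity. If $w$ is
fixed and $u\to\infty$, then $\lim x/yz\ge1$, so $\lambda x$ meets the last
condition of (A2) for all but countably many $\lambda$. We shall evaluate $D$ at
such points, writing $x$ for $\lambda x$. The same summations, with only Lemma
\ref{upper} as input, bound $D(x')$ by the order of the main term for all
$x'\ge z^{3/2}$. Smaller $x'$ are negligible. So the local formulas may be
inserted into \eqref{integrate}, by dominated convergence.

\subsection{Part (i)}
Put $m_k=\frac{L^k}{k!}\min(1,2^{k-K})$. We have $m_{k+1}/m_k\le2L/(k+1)$, with
equality when $k+1\le K$, while $m_{k+1}/m_k=L/(k+1)$ for $k\ge K$. Recall that
$K\ge(2-o(1))L$. For fixed $\eps>0$, the $m_k$ decay geometrically away from
$2L$ once $|k-2L|>\eps L/2$. For fixed $R$, the terms with $k>K-R$ total
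$O_R(m_{\lfloor K-R\rfloor})$. This is $o(\sum_{k\le K}m_k)$, since the ratios
are at most $1+o(1)$ for $k=K+O(1)$. Both conclusions persist with the extra
weight $(1+k/v)^6$. By \eqref{crude}, only those $k$ with $k\sim2L$ and
$K-k\to\infty$ matter in \eqref{sandwich}.

For these $k$, Lemma \ref{annealed} applies with $\theta=\log4$ and
$\kappa_0=0$. It gives
$\pi_k^\pm\sim2^{k-K}\,\E_\theta[\Omega\Lambda]\,\E_\theta\ell^\circ$. Now
$2^{-K}=\eta/Z$, and $e^L/(ZV(w))$ has a positive limit. Therefore
\begin{equation}\label{local1}
D(x)\sim C_0\,\beta(x)\,\eta V(w)^2\,\cP(K,L),
\end{equation}
where $C_0$ depends only on $\alpha$ and on the limit of $w$. Since
$w=y^{o(1)}$, the fundamental lemma of the sieve gives
\begin{equation}\label{H1}
H_1\sim x\eta V(w)^2\int_0^1\beta(\lambda x)\,d\lambda.
\end{equation}
Thus $H\sim C_0\cP(K,L)H_1$. Apply this to a sequence with $\eta=Z^{-4}$ and
with the same $\alpha$ and the same limit of $w$. There we already know that
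$H\sim H_1$. Hence $C_0=1$, and (i) is proved.

\subsection{Parts (ii) and (iii)}
We may assume that $K/v\to\theta\in[1,\log4)$. Put $\rho=\theta/\log2$, so that
$1<\rho<2$ and $2^{s_j}=\rho$. The ratio of $L^k/k!$ to $L^K/\Gamma(K+1)$ is
asymptotic to $\rho^{K-k}$ for bounded $k-K$. By the log-convexity of $\Gamma$
it is at most $(\rho+o(1))^{K-k}$ for all $k$. By \eqref{crude}, the terms of
\eqref{sandwich} with $|k-K|>v/2$ are negligible. By \eqref{fine}, the other
terms, once normalized, are dominated by a sequence decaying geometrically in
$|k-K|$. So Lemma \ref{annealed} may be applied term by term.

Let $\nu'=u\PP_\theta$ in (ii), where $\Delta\sim u$, and let $\nu'=\nu^-$ in
(iii). We obtain
\[
D(x)=V(w)\frac{e^{-L}L^K}{\Gamma(K+1)}\cdot\frac2v
\bigg(\iint\Omega\sum_{k\in\mathbb Z}\rho^{K-k}
\big(1-e^{-2^{k-K}\ell^\circ\Lambda}\big)\,d\nu_\theta\,d\nu'+o(1+|u|)\bigg).
\]
The sum over $k$ is $\asymp(\ell^\circ\Lambda)^{s_0}$. By Lemmas \ref{positive}
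and \ref{cont}, the double integral is therefore $\asymp1+|u|$. Poisson
summation gives
\[
\sum_{k\in\mathbb Z}\rho^{K-k}\big(1-e^{-2^{k-K}r}\big)
=\frac1{\log2}\sum_{j\in\mathbb Z}\big(-\Gamma(-s_j)\big)r^{s_j}e^{-2\pi ijK}
\qquad(r\ge0),
\]
with absolute convergence. Since $v\log2=L$, we conclude that
\begin{equation}\label{local2}
D(x)\sim2V(w)\frac{e^{-L}L^{K-1}}{\Gamma(K+1)}
\sum_j\big(-\Gamma(-s_j)\big)A_{\theta,\alpha}(s_j)\,e^{-2\pi ijK}
\int(\ell^\circ)^{s_j}\,d\nu'.
\end{equation}

In (iii), averaging the last integral over $\lambda$ gives \eqref{defB}. In (ii)
with $w\to\infty$, the integral is $u(\beta(x)^{s_j}+o(1))$, and the Euler
product in the theorem tends to $1$. In (ii) with $w$ fixed, $\beta(x)=1$. On
$[0,T]$ the density of $\PP_\theta$ with respect to $\PP_{\log2}$ is
$\rho^{N_T'}e^{(1-\rho)T\log2}$. So when $2^s=\rho$,
\[
\E_\theta\big(\tau(a_T)2^{-N_T'}\big)^s=e^{(1-2^s)T\log2}\,\E_{\log2}\,\tau(a_T)^s.
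\]
Take $T\log2=\sum_{w<p\le P}1/p$. Under $\PP_{\log2}$, the exponents in $a_T$ of
the primes in $(w,P]$ are independent and geometric, as in \eqref{law}. Letting
$P\to\infty$, we find that $\E_\theta(\ell^\circ)^s$ is the Euler product in the
theorem.

Finally, by Lemma \ref{cont} we may replace the limits $\theta$ and $\alpha$ by
the values specified in the theorem. Inserting \eqref{local2} into
\eqref{integrate} gives \eqref{mainformula}, and Theorem \ref{main} follows.
\qed

\end{document}
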